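\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ta}{\tilde a}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{im}
\newcommand{\algobox}[1]{\begin{center}\fbox{\begin{minipage}{0.9\textwidth}#1\end{minipage}}\end{center}}

\title{Approximation Schemes for Constraint Satisfaction\\ on Linear Patterns}
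\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The weak regularity lemma of Frieze and Kannan yields approximation schemes for dense constraint satisfaction problems. We prove the corresponding theorem for problems whose constraints sit on the linear patterns of $\F_p^n$, such as triples $(x,y,x+y)$, arithmetic progressions, parallelepipeds or affine subspaces. Such an instance has $N=p^n$ variables and may have only $N^2$ constraints of large arity, and each constraint carries its own arbitrary predicate. For every fixed prime, pattern of finite complexity, alphabet and $\eps>0$, we find an assignment whose value is within $\eps$ of the optimum in randomized time $N\cdot\mathrm{polylog}\,N$. Up to the logarithmic factors, this is the time needed to write the assignment down.

The scheme rests on an algorithmic decomposition theorem. Higher-order Goldreich--Levin theorems decompose a function of one point into polynomial phases. We decompose an arbitrary bounded function of a whole pattern into a few products of functions of its points, plus a part that correlates with no such product. The products need not have any algebraic structure. We find them by following a stationary point along a random flag of subspaces, using a Newton-type step to keep the errors from accumulating.
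\end{abstract}

\section{Introduction}

A decomposition theorem splits an object into a part with a short description and a remainder that a given family of tests cannot detect. Two such theorems have classical algorithmic forms. The algorithm of Goldreich and Levin \cite{GL} finds the large Fourier coefficients of a function. The algorithm of Frieze and Kannan \cite{FK} approximates a matrix or tensor by a few tensors of rank one. It gives an approximation scheme for every dense constraint satisfaction problem (CSP); see also \cite{AKK,AFKK}.

Tulsiani and Wolf \cite{TW} carried the first of these algorithms into higher-order Fourier analysis, by computing decompositions of functions on $\F_2^n$ into quadratic phases. Their quadratic Goldreich--Levin theorem has since been made essentially optimal in its query complexity \cite{BC,CBADG} and polynomial in all parameters \cite{ADGG}, and it has been extended to cubic phases \cite{KLT}. As a model for what algorithmic decompositions can do, they pointed to the Frieze--Kannan lemma and its use for CSPs. In this paper we obtain that application for higher-order Fourier analysis, in every degree and every characteristic.

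\paragraph{Constraints on linear patterns.}
Let $V=\F_p^n$ and $N=p^n$. A \emph{system} is a tuple $\Psi=(L_1,\dots,L_k)$ of nonzero linear forms on $\F_p^m$, no two of which are proportional. These are the systems of finite complexity in the sense of \cite{GT10}. Each $L_i$ acts as a map $V^m\to V$, and each $x\in V^m$ gives a \emph{pattern} $(L_1x,\dots,L_kx)$. Examples are the triples $(x_1,x_2,x_1+x_2)$, the $k$-term progressions for $k\le p$, and the parallelepipeds or affine subspaces of a fixed dimension.

An instance of $\Psi$-CSP over a finite alphabet $\Sigma$ attaches to every $x\in V^m$ a payoff function $\pi_x:\Sigma^k\to[0,1]$. The value of an assignment $a:V\to\Sigma$ is
\[ \val(a)=\E_{x\in V^m}\pi_x\big(a(L_1x),\dots,a(L_kx)\big). \]
The payoff functions of different patterns are unrelated.

When $m=k$ and $L_ix=x_i$, this is a dense CSP. In the other examples only a polynomially small fraction of the $k$-tuples carry a constraint. Approximation schemes are known for sparse instances under spectral hypotheses: low threshold rank for arity two \cite{BRS}, and splittability for larger arity \cite{AJT,JST}. Splittability asks that the bipartite graph between two complementary parts of a constraint be an expander. For the triples $(x_1,x_2,x_1+x_2)$ that graph is disconnected, because two of the points determine the third.

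On the algebraic side, higher-order decompositions have been used to estimate affine-invariant parameters \cite{HL,Yos} and to regularize polynomials \cite{BHT}. There, as in the Goldreich--Levin theorems, the input is a function of a single point. We know of no earlier polynomial-time approximation scheme for arbitrary payoffs, even for the triples $(x_1,x_2,x_1+x_2)$ over $\F_2$.

\paragraph{Connections to codes and proof systems.}
The following example shows the difficulty. Choose a random $s:V\to\F_2$, compute its third derivative on every three-dimensional parallelepiped, and let an adversary corrupt 49\% of the results. We want a function whose third derivative agrees with nearly 51\% of the corrupted data. The planted solution has $N$ bits of entropy, so a search through polynomials will not find it. When $p=2$, it is also determined only up to the addition of a quadratic, so its values on a bounded sample of points do not determine the remaining values.

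Systems of affine subspaces are also the query structure of low-degree tests. An approximation scheme for them therefore limits the probabilistically checkable proofs that can be built on this structure.

\subsection{Overview of results and techniques}

Throughout, the prime $p$ and the system $\Psi$ are fixed, and the input is given by an oracle.

\begin{theorem}\label{thm:csp}
Let $\Psi$ be a system of $k\ge2$ forms. There is $c=c(p,\Psi)$ with the following property. For every finite $\Sigma$ and every $\eps>0$ there is a randomized algorithm which, given an instance of $\Psi$-CSP on $\F_p^n$, runs in time $O_{p,\Psi,\Sigma,\eps}(N n^c)$ and with probability at least $0.99$ outputs an assignment $a$ with
\[ \val(a)\ \ge\ \max_{a'}\val(a')-\eps . \]
\end{theorem}

The input has size $N^m$, so the algorithm reads very little of it. The exponent $c$ does not depend on $\eps$. We give no explicit bound for the constant factor, which depends on $\eps$ through the inverse theorem for the Gowers norms.

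The decomposition behind the theorem is as follows. Let $\DD$ be the closed complex unit disc. For $w:V^m\to\mathbb C$, put
\[ \norm{w}_\Psi=\max_{a_1,\dots,a_k:V\to\DD}\Big|\E_{x\in V^m} w(x)\prod_{i=1}^k a_i(L_ix)\Big| . \]
In the dense case this is a form of the cut norm.

\begin{theorem}\label{thm:decomp}
Let $\Psi$ be a system of $k\ge 2$ forms and let $\eps>0$. There is a randomized algorithm which, given $w:V^m\to\DD$, runs in time $O_{p,\Psi,\eps}(Nn^c)$ and with probability at least $0.99$ outputs tables $b_{l,i}:V\to\DD$ such that
\[ w(x)=\frac{\eps}{3}\sum_{l=1}^{T}\prod_{i=1}^k b_{l,i}(L_ix)+R(x),\qquad T\le 9/\eps^2,\qquad \norm{R}_\Psi\le\eps . \]
In the same time one can estimate $\norm{w}_\Psi$ to within $\eps$.
\end{theorem}

The existence of such a decomposition follows from the usual energy argument. The difficulty is to find even one of its terms.

We record two special cases of Theorem \ref{thm:csp}.

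\begin{corollary}\label{cor:lin}
Fix a finite abelian group $A$ and $\eps>0$. Given any $b:V^m\to A$, one can find in randomized time $O(Nn^c)$ a function $a:V\to A$ for which the fraction of satisfied equations $\sum_i\pm a(L_ix)=b(x)$ is within $\eps$ of the largest possible. The signs may be prescribed arbitrarily.
\end{corollary}

This solves the decoding problem above at every noise level. For general systems of equations in three variables over $\F_2$, it is NP-hard to distinguish value $1-\eps$ from value $1/2+\eps$ \cite{Has}.

\begin{corollary}\label{cor:pcp}
Fix $p$, $t$ and $\Sigma$. Suppose a verifier reads a proof $a:\F_p^n\to\Sigma$ on a uniformly random parametrized affine $t$-dimensional subspace, and then applies an efficiently computable predicate that may depend on its input and on the subspace. Its maximum acceptance probability can be approximated to within any constant in randomized time polynomial in $N$ and the input length. In particular, unless $\mathrm{NP}\subseteq\mathrm{BPP}$, no such verifier with proofs of polynomial length and a constant gap exists for an NP-hard language.
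\end{corollary}

The proof has the following components.

\paragraph{Tracking a colouring instead of a solution.}
We fix one nearly optimal product $\prod_i a_i(L_ix)$ and restrict it to the members of a random flag of affine subspaces. There can be too many nearly optimal products to list, since they may come in families parametrized by polynomials. We therefore keep only a colouring with boundedly many colours, such that each $a_i$ is close to \emph{some} function of the colour and of a few unknown polynomials. An induction on $k$ extends the colouring to the next member of the flag. Growing a solution from a small sample is familiar from dense CSPs \cite{AKK,MS}, and growing it one dimension at a time is familiar from list decoding \cite{GL,GRS,GKZ}.

\paragraph{Keeping the errors bounded.}
Each extension multiplies the error by a constant and increases the number of colours, and there are $n$ extensions. To restore the accuracy we choose the target to be a stationary point of a regularized objective, so that it solves a fixed-point equation. Any two points of a pattern are independent. As a result, the linearization of this equation is an integral operator with a bounded kernel, and its range is approximately spanned by a few sampled columns. Adding those columns to the colouring squares the error, as in Newton's method. A boosting step, in the manner of \cite{FK,TTV,TW}, then brings the number of colours back down.

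\paragraph{Optimizing over polynomials.}
The boosting step must maximize an objective that reads several unknown polynomials at several linearly related points. We give an algorithm for all objectives of this kind (Theorem \ref{thm:opt}). It uses an induction on the degree, based on the Bogdanov--Viola lemma \cite{BV} and on self-correction of polynomials \cite{AKKLR}.

\section{Preliminaries}\label{sec:prelim}

We write $\F=\F_p$ and $e(t)=\exp(2\pi it/p)$. Polynomials are $\F$-valued functions. The norm $\norm{\cdot}$ without a subscript is the $L^2$ norm for the uniform probability measure, and ``$u$ is within $r$ of $v$'' means $\norm{u-v}\le r$. All accuracy parameters are less than $1/2$.

A \emph{constant} is a quantity independent of $n$, of the input and of the failure probability $\delta$. An algorithm is \emph{efficient} if it fails with probability at most $\delta$ and runs in time $CN(n\log(1/\delta))^c$. Here $C$ is any constant, while $c$ may depend only on $p$, the system and the degree bounds. Averages are estimated by sampling, using Hoeffding's inequality, and real numbers are needed only to constant precision. An algorithm that approximately maximizes an average with constant success probability can be amplified by repeating it and estimating the value of each output. We give each subroutine a failure probability small enough for a union bound over all calls, and we cut off every loop at the bound proved for it.

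Let $Q$ be a polynomial on $V^m$ and let $a=(a_1,\dots,a_k)$ with $a_i:V\to\DD$. Define
\begin{align*}
T_w(Q;a)&=\E_{x\in V^m}w(x)e(Q(x))\prod_{j}a_j(L_jx),\\
\cD_i^w(Q;a)(y)&=\E_{x:\,L_ix=y}w(x)e(Q(x))\prod_{j\ne i}a_j(L_jx).
\end{align*}
We call $\cD_i^w(Q;a)$ a \emph{dual function of $w$}, and we say that it has degree $d$ if $\deg Q\le d$. Let $\norm{w}_{\Psi,d}$ be the maximum of $|T_w(Q;a)|$ over all $a$ and all $Q$ of degree at most $d$. Thus $\norm{w}_{\Psi,0}=\norm{w}_\Psi$. The phase $e(Q)$ is there for the sake of the induction on $k$. Telescoping and Jensen's inequality give
\begin{equation}\label{eq:lip}
\norm{\cD_i^w(Q;a)-\cD_i^w(Q;a')}\le\norm{w}_\infty\sum_{j\neq i}\norm{a_j-a'_j}.
\end{equation}

\begin{definition}
A \emph{$K$-colouring} is a map $B$ from $V$ to a set of at most $K$ elements, stored as a table. A function $u$ on $V$ is \emph{$(B,D,K)$-simple} if
\[ u(y)=\Gamma\big(B(y),P_1(y),\dots,P_K(y)\big) \]
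for some function $\Gamma$ and some polynomials $P_1,\dots,P_K$ of degree at most $D$.
\end{definition}

Any function of boundedly many simple functions is simple with respect to the common refinement of their colourings, with a larger $K$. A simple approximation to a $\DD$-valued function can be taken $\DD$-valued, by moving each value to the nearest point of $\DD$.

The one deep result we use is the inverse theorem for the Gowers norms.

\begin{theorem}[\cite{BTZ,TZ}]\label{thm:inverse}
For all $p$, $s\ge1$ and $\tau>0$ there is $\eta>0$ such that the following holds. If $u:V\to\DD$ has $\norm{u}_{U^s}\ge\tau$, then $|\E_y u(y)\exp(2\pi iP(y))|\ge\eta$ for some $P:V\to\mathbb R/\Z$ all of whose $s$-fold additive derivatives vanish.
\end{theorem}

After a constant is subtracted, such a $P$ takes values in $p^{-s}\Z/\Z$ \cite{TZ}. By Lucas's theorem, the $j$th base-$p$ digit of $t\in\Z/p^s\Z$ is $\binom{t}{p^j}\bmod p$, which is a polynomial map of degree $p^j$. The degree of a composition of polynomial maps between abelian groups is at most the product of the degrees \cite{AM}. Hence $P$ is a function of $s$ ordinary polynomials of degree at most $sp^s$.

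The next lemma is a standard consequence.

\begin{lemma}\label{lem:dual}
Put $d'=(k+d)p^{k+d}$. For every $\tau>0$ there is a constant $K$ such that every dual function of degree $d$ of the constant function $1$ is within $\tau$ of a function of $K$ polynomials of degree at most $d'$.
\end{lemma}

\begin{proof}
Let $G=\cD_i^1(Q;a)$ and $s=k+d$. We first check that
\begin{equation}\label{eq:vn}
\big|\E_y G(y)u(y)\big|\le\norm{u}_{U^s}\qquad\text{for all } u:V\to\DD .
\end{equation}
Choose $c_1,\dots,c_s\in\F^m$ with $L_i(c_t)=1$ for all $t$, such that each $L_j$ with $j\ne i$ vanishes on some $c_t$. In the average of $u(L_ix)e(Q(x))\prod_{j\ne i}a_j(L_jx)$, replace $x$ by $x+\sum_t c_th_t$ and average over $h_1,\dots,h_s\in V$. For fixed $x$, each factor $a_j$ is independent of some $h_t$. So is each monomial of $Q$, since $s>d$. Applying the Cauchy--Schwarz inequality once in each $h_t$ gives \eqref{eq:vn}.

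Now let $\cB$ be a partition of $V$ generated by polynomials, initially trivial, and let $G'=G-\E[G|\cB]$. If $\norm{G'}>\tau$, then \eqref{eq:vn} with $u=\overline{G'}/2$ gives $\norm{u}_{U^s}>\tau^2/2$. By Theorem \ref{thm:inverse}, adding $s$ polynomials of degree at most $d'$ to $\cB$ increases $\norm{\E[G|\cB]}^2$ by a positive constant. This can happen only a bounded number of times.
\end{proof}

Finally we state our tool for optimizing over polynomials. Fix $m$, $m'$, $r$ and degrees $d_1,\dots,d_r\le d$. Let $\cP(V)$ be the vector space of maps $P:V^m\to\F^r$ whose $j$th coordinate has degree at most $d_j$. For a linear map $\alpha:V'\to V$, define $\alpha^*P\in\cP(V')$ by
\[ \alpha^*P(y_1,\dots,y_m)=P(\alpha y_1,\dots,\alpha y_m). \]
We identify $x\in V^{m'}$ with the linear map $\F^{m'}\to V$ that sends the standard basis to the entries of $x$. Then $x^*P$ is the table of $P$ on all $m$-tuples of linear combinations of these entries. A \emph{local objective} is a function of the form
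\[ \val_F(P)=\E_{x\in V^{m'}}F(x,x^*P),\qquad F:V^{m'}\times\cP(\F^{m'})\to[-1,1]. \]

\begin{theorem}\label{thm:opt}
For every $\eps>0$ there is an algorithm which, given oracle access to $F$, outputs with probability at least $1-\delta$ a map $P\in\cP(V)$ with $\val_F(P)\ge\max\val_F-\eps$. It runs in time $C(n\log(1/\delta))^c$, where $C$ is a constant and $c$ depends only on $p,d,m,m'$.
\end{theorem}

The proof is in Section \ref{sec:opt} and is independent of Sections \ref{sec:reduction} and \ref{sec:find}.

\begin{remark}\label{rem:use}
We shall use the theorem as follows. Let $B$ be a given colouring. Consider a bounded average over $x\in V^{m'}$ that reads a polynomial $Q$ on $V^m$, and boundedly many $(B,D,K)$-simple functions, at fixed linear images of $x$. Suppose the simple functions take values in a fixed finite set. Then there are only boundedly many choices for their outer functions $\Gamma$. For each choice the average is a local objective in the unknown polynomials, where a polynomial on $V$ is read as $P(y,0,\dots,0)$. So we can maximize the average to within any constant, over all $Q$ of degree at most $d$ and all such simple functions.
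\end{remark}

\section{From constraint satisfaction to finding one product}\label{sec:reduction}

We prove the following two statements together, by induction on $k$.

\begin{theorem}\label{thm:find}
For every system of $k\ge2$ forms, every $d\ge0$ and every $\eps>0$, there is an efficient algorithm \textup{\texttt{Find-Product}} which, given $w:V^m\to\DD$, outputs a polynomial $Q$ of degree at most $d$ and tables $a_i:V\to\DD$ with $\re T_w(Q;a)\ge\norm{w}_{\Psi,d}-\eps$.
\end{theorem}

\begin{theorem}\label{thm:cover}
For every system of $k\ge1$ forms, every $d\ge0$ and every $\eps>0$, there are a constant $K$ and an efficient algorithm \textup{\texttt{Cover}} which, given $w:V^m\to\DD$, outputs a $K$-colouring $B$ with the following property. Every dual function of $w$ of degree $d$ is within $\eps$ of a $(B,d',K)$-simple function, where $d'$ is as in Lemma \ref{lem:dual}.
\end{theorem}

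In this section we show that Theorem \ref{thm:find} implies Theorem \ref{thm:cover} for the same system, and we deduce the results of the introduction. In Section \ref{sec:find} we prove Theorem \ref{thm:cover} for $k=1$, and we prove Theorem \ref{thm:find} for $k$ forms from Theorem \ref{thm:cover} for $k-1$ forms.

\begin{lemma}\label{lem:terms}
For all $H$ and $\tau>0$ there is a constant $K$ with the following property. Let
\[ u(x)=\sum_{l}e(Q_l(x))\prod_j b_{l,j}(L_jx) \]
have at most $H$ terms, where $\deg Q_l\le d$ and the $b_{l,j}$ are given tables bounded by $H$. Then one can efficiently compute a $K$-colouring $B$ such that every dual function of $u$ of degree $d$ is within $\tau$ of a $(B,d',K)$-simple function.
\end{lemma}

\begin{proof}
Let $B(y)$ list all the numbers $b_{l,j}(y)$, rounded to a small constant precision. We have
\[ \cD_i^u(Q;a)=H^{k-1}\sum_l b_{l,i}\cdot\cD_i^1\big(Q+Q_l;\,(a_jb_{l,j}/H)_j\big). \]
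Apply Lemma \ref{lem:dual} to each term, with accuracy $\tau/(2H^{k+1})$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:decomp} and \ref{thm:cover}, given Theorem \ref{thm:find}]
Let $\eta>0$. Start with $R=w$ and repeat the following step. Apply \texttt{Find-Product} to $R/(1+1/\eta)$ to find $(Q,a)$ with $\re T_R(Q;a)\ge\norm{R}_{\Psi,d}-\eta$. Estimate $\re T_R(Q;a)$ to within $\eta/2$. If the estimate is less than $3\eta/2$, stop. Otherwise subtract from $R$ the complex conjugate of $\eta\, e(Q)\prod_ia_i\circ L_i$.

Each subtraction lowers $\norm{R}^2$ by at least $2\eta^2-\eta^2$. So there are at most $\eta^{-2}$ subtractions, and $\norm{R}_\infty\le1+1/\eta$ throughout. At the end $\norm{R}_{\Psi,d}\le3\eta$. Taking $d=0$ and $\eta=\eps/3$ gives the decomposition in Theorem \ref{thm:decomp}. The estimate of $\norm{w}_\Psi$ comes from a single call to \texttt{Find-Product}.

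For Theorem \ref{thm:cover}, note that every dual function of $R$ of degree $d$ has $L^1$ norm at most $\norm{R}_{\Psi,d}\le 3\eta$. Apply Lemma \ref{lem:terms} to $w-R$ with $\tau=\eta$. Every dual function of $w$ of degree $d$ is then at $L^1$ distance at most $4\eta$ from a simple function, which we may take to be $\DD$-valued. The $L^2$ distance is at most $\sqrt{8\eta}$, so $\eta=\eps^2/8$ suffices.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:csp}]
If $N<k^2/\eps$, use exhaustive search. Otherwise put $\gamma=\eps/(2k|\Sigma|^k)$. For each $\sigma\in\Sigma^k$, run \texttt{Cover} on $w_\sigma(x)=\pi_x(\sigma)$ with $d=0$ and accuracy $\gamma$. Let $B$ be the common refinement of the resulting colourings. We claim that for some constant $K$ there is a $(B,d',K)$-simple assignment whose value is within $3\eps$ of the optimum. By Remark \ref{rem:use} we can then find an assignment within $4\eps$ of the optimum and write out its table. Rescaling $\eps$ proves the theorem.

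To prove the claim, let $a$ be optimal and let $g_s$ be the indicator function of $\{y:a(y)=s\}$. For a partition $\cB$ of $V$, put $g_s^{\cB}=\E[g_s|\cB]$ and
\[ \val(\cB)=\sum_{\sigma\in\Sigma^k}T_{w_\sigma}\big(0;g^{\cB}_{\sigma_1},\dots,g^{\cB}_{\sigma_k}\big). \]
The same expression with $g_s$ in place of $g_s^\cB$ equals $\val(a)$.

Start with the partition into the colour classes of $B$, and suppose that $\val(\cB)<\val(a)-\eps$. By telescoping there are $s\in\Sigma$ and a dual function $G$ of some $w_\sigma$ with $|\E\, G\cdot(g_s-g_s^\cB)|\ge2\gamma$. The function $G$ is within $\gamma$ of a $\DD$-valued simple function $\tilde G$. Refine $\cB$ to $\cB'$ by the polynomials that occur in $\tilde G$. Then
\[ \gamma\le\big|\E\,\tilde G\cdot(g_s-g_s^\cB)\big|=\big|\E\,\tilde G\cdot(g_s^{\cB'}-g_s^\cB)\big|\le\norm{g_s^{\cB'}-g_s^\cB}. \]
Hence $\sum_s\norm{g_s^\cB}^2$, which is at most $1$, increases by at least $\gamma^2$. After boundedly many steps we reach a partition $\cB$, generated by $B$ and boundedly many polynomials of degree at most $d'$, with $\val(\cB)\ge\val(a)-\eps$.

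It remains to round. Let $Z:V\to\F^t$ be a uniformly random polynomial map of degree at most $k-1$, where $p^t\ge k|\Sigma|/\eps$. Its values at any $k$ distinct points are independent and uniform. Define $a'(y)$ as a function of $Z(y)$ and of the part of $\cB$ containing $y$, in such a way that its distribution is within $\eps/k$ of $(g_s^\cB(y))_{s\in\Sigma}$ in total variation. The points of a random pattern are distinct except with probability $k^2/N\le\eps$. So $\E_Z\val(a')\ge\val(\cB)-2\eps$, and some $Z$ gives the simple assignment we need.
\end{proof}

\section{Finding a correlated product over $\F_p^n$}\label{sec:find}

\subsection{Compressing a colouring}

Our first procedure replaces a large colouring by a small one. What matters is that the constants $K$ and $r'$ below do not depend on the size of the input colouring.

\begin{lemma}\label{lem:compress}
Let $k\ge1$, $d\ge0$ and $\theta>0$. There are constants $K$ and $r'>0$ such that, for all $D$ and $K'$, there is an algorithm \textup{\texttt{Compress}} with the following guarantee. It takes $w:V^m\to\DD$ and a nonempty list of $K'$-colourings, and outputs a $K$-colouring $B$. Suppose that, for some $B'$ in the list, each $a_j:V\to\DD$ is within $r'$ of a $(B',D,K')$-simple function. Then for every $i$ and every $Q$ of degree at most $d$, the function $\cD_i^w(Q;a)$ is within $\theta$ of a $(B,d',K)$-simple function.

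The algorithm is efficient, apart from a factor polynomial in the length of the list.
\end{lemma}

\begin{proof}
Let $H=3^{\lceil30/\theta^2\rceil}$ and $r'=\theta/(20kH)$, and fix a finite $r'$-net of $\DD$. Call $(Q,\ta)$ a \emph{candidate} if $\deg Q\le d$ and, for some $B'$ in the list, all the $\ta_j$ are $(B',D,K')$-simple with values in the net.

For any bounded $R$, the quantity $\norm{\cD_i^R(Q;\ta)}^2$ is an average over the pairs $(x,x')$ with $L_ix=L_ix'$. These pairs are parametrized linearly by $V^{2m-1}$. So Remark \ref{rem:use} allows us to maximize this quantity over the candidates.

\algobox{
\texttt{Compress}
\begin{itemize}
\item[-] Set $R=w$.
\item[-] For each $i$, find a candidate that maximizes $\norm{\cD_i^R(Q;\ta)}^2$ to within $\theta^2/20$. By sampling, compute a table $b$ with $\norm{b-\cD_i^R(Q;\ta)}_\infty\le\theta/20$.
\item[-] If $\norm{b}>\theta/4$ for some $i$, take the corresponding candidate and put $u=e(Q)\prod_{j\ne i}\ta_j\circ L_j$. Replace $R$ by $R-\bar u\cdot(b\circ L_i)$ and return to the previous step.
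\item[-] Otherwise output the colouring that Lemma \ref{lem:terms} gives for $w-R$ with $\tau=\theta/2$.
\end{itemize}}

Consider an update, and write $G=\cD_i^R(Q;\ta)$. Since $|u|\le1$,
\[ \norm{R-\bar u\cdot(b\circ L_i)}^2\le\norm{R}^2-2\re\E\, G\bar b+\norm{b}^2=\norm{R}^2-\norm{G}^2+\norm{G-b}^2 . \]
We have $\norm{G}\ge\theta/5$, so $\norm{R}^2$ drops by at least $\theta^2/30$. There are therefore at most $30/\theta^2$ updates. Each update at most triples $\max(1,\norm{R}_\infty)$, so $R$ and all the tables are bounded by $H$. The constant $K$ from Lemma \ref{lem:terms} thus depends on $\theta$, $p$, $\Psi$ and $d$ only.

When the loop ends, every candidate satisfies $\norm{\cD_i^R(Q;\ta)}^2\le(0.3\theta)^2+\theta^2/20\le(0.4\theta)^2$ for every $i$. If $a$ is as in the statement, there is a candidate $(Q,\ta)$ with $\norm{a_j-\ta_j}\le2r'$ for all $j$. By \eqref{eq:lip},
\[ \norm{\cD_i^R(Q;a)}\le0.4\theta+2kHr'=\theta/2 . \]
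Finally, $\cD_i^w(Q;a)=\cD_i^R(Q;a)+\cD_i^{w-R}(Q;a)$, and the last term is within $\theta/2$ of a simple function.
\end{proof}

When $k=1$, the dual functions do not depend on $a$. Running \texttt{Compress} with the constant colouring therefore proves Theorem \ref{thm:cover} for $k=1$. For the rest of this section we assume that $k\ge2$ and that Theorem \ref{thm:cover} holds for all systems of $k-1$ forms and all degrees.

\subsection{Sharpening an approximation}

Fix $\beta\ge1$, and let $\phi(z)$ be the point of $\DD$ nearest to $\beta\bar z$. The map $\phi$ is $\beta$-Lipschitz. We say that $(Q,a)$ is \emph{$\tau$-stationary} for $w$ if
\[ \norm{a_i-\phi(\cD_i^w(Q;a))}\le\tau\qquad\text{for all } i. \]

\begin{lemma}\label{lem:target}
Every $w:V^m\to\DD$ has a $0$-stationary pair $(Q,a)$ with $\deg Q\le d$ and $\re T_w(Q;a)\ge\norm{w}_{\Psi,d}-k/(2\beta)$.
\end{lemma}

\begin{proof}
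Let $(Q,a)$ maximize $\re T_w(Q;a)-\frac1{2\beta}\sum_i\norm{a_i}^2$. The inequality follows by comparison with a pair that attains $\norm{w}_{\Psi,d}$. For each $i$ and $y$, the value $a_i(y)$ maximizes $\re(zG)-|z|^2/(2\beta)$ over $z\in\DD$, where $G=\cD_i^w(Q;a)(y)$. The unique maximizer is $\phi(G)$.
\end{proof}

A rough approximation to a stationary pair can be improved to any accuracy, at the price of more colours. The algorithm needs only the colouring, and never learns the approximation itself.

\begin{lemma}\label{lem:sharpen}
Put $\rho_0=1/(2k^2\beta)$, and let $0<\tau\le\rho_0/4$ and $D\ge d$. For every $K$ there are a constant $K^+$ and an algorithm \textup{\texttt{Sharpen}} which, given $w:V^m\to\DD$ and a $K$-colouring $B$, outputs a random $K^+$-colouring $B^+$ in time $O(Nn^c)$, with the following guarantee.

Fix a $\tau$-stationary pair $(Q,a)$ with $\deg Q\le d$, and suppose that each $a_i$ is within $\rho_0$ of a $(B,D,K)$-simple function. Then with probability at least $1/2$, each $a_i$ is within $3\tau$ of a $(B^+,D,K^+)$-simple function.
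\end{lemma}

\begin{proof}
We describe one round. Suppose that $\norm{a_j-\ta_j}\le\rho\le\rho_0$ for all $j$, where the $\ta_j$ are simple and $\DD$-valued. Put $u_j=a_j-\ta_j$ and fix $i$. Evaluate each function with index $j$ at $L_jx$, and let all indices below differ from $i$. Telescoping twice gives
\[ \Big|\prod_j a_j-\prod_j\ta_j-\sum_ju_j\prod_{l\ne j}\ta_l\Big|\le\sum_{j<l}|u_j||u_l| . \]
For $j\neq l$ the points $L_jx$ and $L_lx$ are independent and uniform. Hence the function $|u_j(L_jx)||u_l(L_lx)|$ has $L^2$ norm at most $\rho^2$, and so does its conditional expectation given $L_ix$. It follows that $\cD_i^w(Q;a)$ is within $k^2\rho^2/2$ of a sum of $k$ functions of the form
\[ G(y)=\E_{x:\,L_ix=y}w(x)e(Q(x))\,v(L_jx)\prod_{l\ne i,j}\ta_l(L_lx), \]
where $j\ne i$ and $v$ is $u_j$ or $\ta_j$.

Choose coordinates on $\F^m$ in which $L_i$ and $L_j$ are the first two coordinates. Write $x=x(y,z)$, where $y=L_ix$ and $z\in V^{m-1}$ lists the other coordinates. Then $G(y)$ is an average over $z$. Replace it by the average $\tilde G(y)$ over $t$ independent samples $z_1,\dots,z_t$, using the same samples for every $y$. Since $|v|\le2$, the expectation of $\norm{G-\tilde G}^2$ is at most $4/t$.

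For a fixed sample $z$, the factor $v(L_jx(y,z))$ \emph{does not depend on $y$}. The function $Q(x(y,z))$ is a polynomial in $y$ of degree at most $d$. Each $L_lx(y,z)$ is an affine function of $y$, so $\ta_l(L_lx(y,z))$ is a function of the colour $B(L_lx(y,z))$ and of boundedly many polynomials in $y$ of degree at most $D$.

The new colour of $y$ records all the colours $B(L_lx(y,z))$ and all the values $w(x(y,z))$, the latter rounded to a small constant precision. Here $z$ runs over the samples for all pairs $(i,j)$. Up to the rounding error, each $\tilde G$ is simple for the new colouring.

Take $t$ to be a large constant. Then, with probability as close to $1$ as we wish, every $\cD_i^w(Q;a)$ is within $k^2\rho^2/2+\tau/\beta$ of a simple function. Applying $\phi$ and using stationarity, each $a_i$ is within
\[ \beta k^2\rho^2/2+2\tau\ \le\ \rho/4+2\tau\ \le\ \rho_0 \]
of a $\DD$-valued simple function. The map $\rho\mapsto\rho/4+2\tau$ has fixed point $8\tau/3$, so a bounded number of rounds brings the error below $3\tau$.
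\end{proof}

\subsection{Restricting to a random flag}

Fix $w$ and a $0$-stationary pair $(Q,a)$. Let $v_1,\dots,v_n$ be a uniformly random basis of $V$, and let $V_j$ be the span of $v_1,\dots,v_j$. For $z\in V^m$, the \emph{cell} $(z,j)$ consists of the functions
\[ w^z(x)=w(z+x),\qquad Q^z(x)=Q(z+x),\qquad a_i^z(y)=a_i(L_iz+y), \]
for $x\in V_j^m$ and $y\in V_j$. Dual functions and norms in a cell are taken with $V_j$ in place of $V$. We call the cell \emph{$\tau$-good} if $(Q^z,a^z)$ is $\tau$-stationary for $w^z$.

\begin{lemma}\label{lem:flag}
For every $\tau>0$ there is a constant $j_0$ with the following property. Let $z_0\in V^m$ be uniform and independent of the basis. With probability at least $0.9$, the cells $(z_0+cv_{j+1},j)$ are $\tau$-good for all $c\in\F^m$ and all $j_0\le j<n$.
\end{lemma}

\begin{proof}
Fix $i$, $j$ and $c$. The point $z=z_0+cv_{j+1}$ is uniform and independent of $V_j$. Use coordinates $x=(y,x')$ with $y=L_ix$ and $x'\in V^{m-1}$, and put
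\[ G(y,x')=w(x)e(Q(x))\prod_{l\ne i}a_l(L_lx)-\cD_i^w(Q;a)(y). \]
Then $|G|\le2$, and $G$ has mean zero in $x'$ for every $y$. Expanding the square gives
\[ \E\big\lVert\cD_i^{w^z}(Q^z;a^z)-\cD_i^w(Q;a)(L_iz+\cdot)\big\rVert^2=\E\,G(y,x')\overline{G(y,x'+h)} . \]
On the right, $y$ and $x'$ are uniform, $h$ is uniform in $V_j^{m-1}$, and the three are independent.

The entries of $h$ are linearly independent except with probability $p^{m-1-j}$. In that case $h$ is uniform among the linearly independent tuples in $V^{m-1}$. The same holds for a uniform element of $V^{m-1}$, so the two distributions are within $p^{m-1-j}$ in total variation. For uniform $h$ the right-hand side vanishes. Hence it is at most $8p^{m-1-j}$.

If the norm on the left is at most $\tau/\beta$ for every $i$, then the cell is $\tau$-good. By Markov's inequality, the total probability of failure is at most $\sum_{j\ge j_0}8kp^{2m-1-j}\beta^2/\tau^2$. This is less than $0.1$ for a large constant $j_0$.
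\end{proof}

The cell $(z_0,n)$ is a translate of the whole instance, so it is always $\tau$-good.

\subsection{Extending to the next subspace}

This is the step that uses the induction on $k$. Suppose we approximately know one of the functions on $V_j$. We absorb its colour into $w$ and its polynomials into $Q$, which leaves a system of $k-1$ forms.

\begin{lemma}\label{lem:extend}
There is $D\ge d$, depending only on $p$, $k$ and $d$, such that for all $K$ and $r>0$ there are a constant $K_1$ and an efficient algorithm \textup{\texttt{Extend}} with the following guarantee. It takes $w$, $z_0$, the basis and a $K$-colouring $B$ of $V_j$, and outputs a $K_1$-colouring $B_1$ of $V_{j+1}$.

Suppose that the cells $(z_0+cv_{j+1},j)$ are $\tau$-good for all $c\in\F^m$, and that on $V_j$ each $a_i^{z_0}$ is within $r$ of a $(B,d',K)$-simple function. Then on $V_{j+1}$ each $a_i^{z_0}$ is within $2\beta r+\tau$ of a $(B_1,D,K_1)$-simple function.
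\end{lemma}

\begin{proof}
Fix $i$ and $t\in\F$. Choose $l\ne i$ and $c\in\F^m$ with $L_l(c)=0$ and $L_i(c)=t$, and put $z=z_0+cv_{j+1}$. For $y\in V_j$ we have
\[ a_l^z(y)=a_l^{z_0}(y)\qquad\text{and}\qquad a_i^z(y)=a_i^{z_0}(tv_{j+1}+y). \]

Let $\ta_l=\Gamma(B,P)$ be a $\DD$-valued simple function within $r$ of $a_l^z$, where $P:V_j\to\F^K$ has degree at most $d'$. Expanding $\Gamma$ in characters of $\F^K$ gives
\[ \ta_l=\sum_{b,\xi}\gamma_{b,\xi}\,1_{B=b}\;e(\xi\cdot P), \]
with at most $Kp^K$ terms and with $|\gamma_{b,\xi}|\le1$. Put $w_b(x)=w^z(x)1_{B(L_lx)=b}$. By \eqref{eq:lip}, the function $\cD_i^{w^z}(Q^z;a^z)$ is within $r$ of
\[ \sum_{b,\xi}\gamma_{b,\xi}\;\cD_i^{w_b}\big(Q^z+\xi\cdot P\circ L_l;\,(a^z_s)_{s\ne l}\big). \]
The dual functions in this sum belong to the system with $L_l$ removed, and they have degree $d'$.

The algorithm has oracle access to each $w_b$. It runs \texttt{Cover} on each of them, for the smaller system, with degree $d'$ and accuracy $r/(Kp^K)$. For the common refinement of the resulting colourings, $\cD_i^{w^z}(Q^z;a^z)$ is within $2r$ of a simple function whose degree $D$ depends only on $p$, $k$ and $d'$. Since the cell $(z,j)$ is $\tau$-good, $a_i^z$ is within $2\beta r+\tau$ of a simple function.

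Let $B_1(tv_{j+1}+y)$ record $t$, together with the colours of $y$ obtained for this $t$ and all $i$. Extend each polynomial on $V_j$ to $V_{j+1}$ by making it independent of $t$. The approximations on the $p$ cosets then combine into one simple function on $V_{j+1}$.
\end{proof}

\subsection{Putting things together}

\begin{proof}[Proof of Theorem \ref{thm:find}]
We choose the constants in the following order. Put
\[ \beta=k/\eps,\qquad\rho_0=\frac1{2k^2\beta},\qquad r=\frac{\rho_0}{4\beta},\qquad\theta=\frac r{2\beta}. \]
Let $K_0$ and $r'$ be the constants that Lemma \ref{lem:compress} gives for $\theta$. Put $\tau=\min(r/2,r'/3)$, take $j_0$ from Lemma \ref{lem:flag}, and put $K=\max(K_0,p^{j_0})$. Lemma \ref{lem:extend} now gives $D$ and $K_1$. Lemma \ref{lem:sharpen}, applied with $K_1$, gives $K^+$. We run \texttt{Compress} with this $D$ and with $K'=K^+$, which does not affect $K_0$ or $r'$.

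If $n\le j_0$, use exhaustive search over a net. Otherwise proceed as follows.

\algobox{
\texttt{Find-Product}
\begin{itemize}
\item[-] Choose $z_0$ and $v_1,\dots,v_n$ at random. Give each point of $V_{j_0}$ its own colour, and call this colouring $B_{j_0}$.
\item[-] For $j=j_0,\dots,n-1$:
\begin{itemize}
\item[(a)] Apply \texttt{Extend} to $B_j$, obtaining a colouring of $V_{j+1}$.
\item[(b)] Apply \texttt{Sharpen} to this colouring $\lceil\log_2(100n)\rceil$ times independently, with the function $w^{z_0}$ on $V_{j+1}^m$.
\item[(c)] Apply \texttt{Compress} to the resulting list, with the same function, obtaining $B_{j+1}$.
\end{itemize}
\item[-] Maximize $\re T_{w^{z_0}}$ to within $\eps$, over all polynomials of degree at most $d$ and all $(B_n,d',K)$-simple functions with values in an $r$-net of $\DD$. Translate the result back by $z_0$ and output it.
\end{itemize}}

Fix a pair $(Q,a)$ as in Lemma \ref{lem:target}. It depends only on $w$, so the event of Lemma \ref{lem:flag} holds with probability at least $0.9$. Assume that it does. We show by induction on $j$ that
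\begin{equation}\label{eq:inv}
\text{on $V_j$, each $a_i^{z_0}$ is within $r$ of a $(B_j,d',K)$-simple function.}
\end{equation}
This is trivial for $j=j_0$. Suppose that it holds for $j$.

After step (a), each $a_i^{z_0}$ is within $2\beta r+\tau\le\rho_0$ of a simple function on $V_{j+1}$. The cell $(z_0,j+1)$ is $\tau$-good, and $\tau\le\rho_0/4$, so Lemma \ref{lem:sharpen} applies. Except with probability $1/(100n)$, one of the colourings from step (b) reduces the error to $3\tau\le r'$ for all $i$. After step (c), each $\cD_i^{w^{z_0}}(Q^{z_0};a^{z_0})$ is within $\theta$ of a $(B_{j+1},d',K)$-simple function. Applying $\phi$, we find that each $a_i^{z_0}$ is within $\beta\theta+\tau\le r$ of such a function. This is \eqref{eq:inv} for $j+1$.

By \eqref{eq:inv} for $j=n$, the class searched in the last step contains a pair of value at least
\[ \re T_w(Q;a)-2kr\ \ge\ \norm{w}_{\Psi,d}-\eps . \]
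Remark \ref{rem:use} finds a pair of value at least $\norm{w}_{\Psi,d}-2\eps$. The whole algorithm succeeds with probability at least $0.8$. We amplify this probability and rescale $\eps$.

Round $j$ takes time $O(p^j)$ times a power of $n$. That power depends only on $p$, $\Psi$ and the degrees, and none of these depends on $\eps$. The total time is therefore $O(Nn^c)$.
\end{proof}

\section{Optimizing local objectives over polynomials}\label{sec:opt}

We now prove Theorem \ref{thm:opt}, by induction on $d$. When $d=0$ there are only $p^r$ maps, and we estimate the value of each. So let $d\ge1$, and assume the theorem in degree $d-1$ for all $m$, $m'$ and $r$. In this section an algorithm is \emph{fast} if its running time is as in Theorem \ref{thm:opt}. Polynomials are stored by their coefficients.

\subsection{Searching near a known polynomial}

Let $W$ be a vector space over $\F$. For $g:W\to\F^r$ and $h\in W^{d+1}$, put
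\[ g^h(y)=-\sum_{0\ne\omega\in\{0,1\}^{d+1}}(-1)^{|\omega|}g(y+\omega\cdot h),\qquad\rho(g)=\Pr_{y,h}\big[g^h(y)\ne g(y)\big]. \]
The map $g$ has degree at most $d$ exactly when $\rho(g)=0$. We need the majority argument of \cite{AKKLR} in the following form.

\begin{lemma}\label{lem:correct}
If $\rho(g)\le2^{-2d-4}$, then there is a map $P$ of degree at most $d$ such that $\Pr_h[g^h(y)\ne P(y)]\le2^{d+2}\rho(g)$ for every $y$.
\end{lemma}

\begin{proof}
Write $\rho=\rho(g)$. Fix $y$ and take independent $h$ and $h'$. For $\omega\ne0$ the point $y+\omega\cdot h$ is uniform, so $(g^{h'})^h(y)=g^h(y)$ except with probability $2^{d+1}\rho$. The left-hand side is symmetric in $h$ and $h'$. Hence $g^h(y)=g^{h'}(y)$ except with probability $2^{d+2}\rho$. Let $P(y)$ be the most likely value of $g^h(y)$. It satisfies the stated inequality.

Now fix $y$ and $h$. Choose $u_0,\dots,u_{d+1}\in W^{d+1}$ at random and put $u(\omega)=u_0+\sum_i\omega_iu_i$. With probability at least $1-2^{2d+3}\rho-2^{d+1}\rho>0$, both of the following hold. First, $P(y+\omega\cdot h)=g^{u(\omega)}(y+\omega\cdot h)$ for every $\omega$. Second, for every $\omega'\ne0$, the alternating sum of $g$ vanishes on the uniformly random parallelepiped $(y+\omega\cdot h+\omega'\cdot u(\omega))_\omega$. Together they give $\sum_\omega(-1)^{|\omega|}P(y+\omega\cdot h)=0$.
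\end{proof}

\begin{lemma}\label{lem:near}
Take $d_1=\dots=d_r=d$, and let $\eta,\eps>0$. There is a fast algorithm which, given a local objective $F$ and a map $Q\in\cP(V)$, outputs $P\in\cP(V)$ such that $\val_F(P)\ge\val_F(P^*)-\eps$ for every $P^*\in\cP(V)$ that satisfies
\[ \big|\E\, e(P^*_j-Q_j)\big|\ge\eta\qquad\text{for all } j\le r. \]
\end{lemma}

\begin{proof}
Put $W=V^m$. We first recall the lemma of Bogdanov and Viola \cite{BV}; see also \cite{GT09}. If $G$ is a polynomial on $W$ and $\mu=\E\, e(G)$, then
\[ \E_{h\in W} e\big(G(y+h)-G(y)\big)=\mu\, e(-G(y)). \]
When $|\mu|\ge\eta$, the $p$ possible values of the right-hand side are at least $4\eta/p$ apart. So, by Chebyshev's inequality, a bounded number of suitable derivatives of $G$ determine $G(y)$ for all but any prescribed constant fraction of the points $y$.

Apply this to each $P_j^*-Q_j$. For any constant $\tau>0$, the map $P^*$ agrees outside a set of density $\tau$ with a map of the form $g=Q+\Gamma(R)$. Here $R:W\to\F^{r'}$ has degree at most $d-1$, the number $r'$ is a constant, and $\Gamma:\F^{r'}\to\F^r$ is some function.

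Extend $F$ by zero to tables that are not polynomial. Let $q=p^{mm'}$ be the number of entries in a table, and put $\lambda=q\,2^{2d+6}$. Define
\[ J(g)=\E_{x,h}F(x,x^*g^h)-\lambda\rho(g). \]
For each $\Gamma$, the quantity $J(Q+\Gamma(R))/(1+\lambda)$ is a local objective in $R$, with $m'+m(d+2)$ vector variables. By the induction hypothesis we can find a map $g$ of this form that maximizes $J$ to within $\eps/2$.

If $g^*$ agrees with $P^*$ outside a set of density $\tau$, then $J(g^*)\ge\val_F(P^*)-(2q+\lambda)2^{d+1}\tau$. Choosing $\tau$ small, we obtain $J(g)\ge\val_F(P^*)-\eps\ge-2$. This forces $\rho(g)\le3/\lambda\le2^{-2d-4}$. Let $P$ be the map given by Lemma \ref{lem:correct}. Then
\[ \val_F(P)\ge\E_{x,h}F(x,x^*g^h)-2q\,2^{d+2}\rho(g)\ge J(g). \]
For each $y$ we have $g^h(y)=P(y)$ with probability at least $3/4$. So we can evaluate $P$ by a majority vote, and recover its coefficients by interpolation at $O((mn)^d)$ points.
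\end{proof}

\subsection{Listing the correlated phases}

There may be very many polynomials that correlate with a given function. The next lemma lists them up to a biased difference.

\begin{lemma}\label{lem:list}
Let $\eta,\delta_0>0$ be constants. There is a fast algorithm which, given $f:\F^\nu\to\DD$, outputs a list of boundedly many polynomials of degree at most $d$, with the following guarantee. For each fixed $P^*$ of degree at most $d$ with $|\E\, f e(P^*)|\ge\eta$, with probability at least $1-\delta_0$ some $Q$ in the list satisfies $|\E\, e(P^*-Q)|\ge\eta^2/80$.
\end{lemma}

\begin{proof}
Choose $y\in\F^\nu$ at random, and let $W_j$ be the set of points that agree with $y$ beyond the $j$th coordinate. As $j$ decreases from $\nu$ to $0$, the averages $\E_{W_j}fe(P^*)$ form a martingale bounded by $1$. Stop it when its modulus first falls below $\eta/2$. By optional stopping, with probability at least $\eta/2$ this never happens. Assume that it does not.

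Put $\gamma=\eta/20$. For each $j$ we construct a list of at most $\gamma^{-2}$ polynomials on $W_j$, one of which satisfies
\[ \big|\E_{W_j}e(P^*-Q)\big|\ge5\gamma^2=\eta^2/80 . \]
For $j=0$ the zero polynomial will do.

Given the list for $W_j$, extend each member $Q$ to $W_{j+1}$ so that it does not depend on the new coordinate $y_{j+1}$. Form all the polynomials $Q+ty_{j+1}$ with $t\in\F$. Expanding the indicator function of $W_j$ in characters shows that one of them, say $Q'$, satisfies $|\E_{W_{j+1}}e(P^*-Q')|\ge5\gamma^2/p$. By Lemma \ref{lem:near} we can therefore compete with $P^*$ for any local objective on $W_{j+1}$, by trying every member of this enlarged list.

Start with $R=f$ on $W_{j+1}$, and with an empty new list. For each $\zeta\in\{\pm1,\pm i\}$, find a polynomial $P$ with
\[ \re\zeta\,\E\, Re(P)\ \ge\ \re\zeta\,\E\, Re(P^*)-\gamma, \]
and estimate the left-hand side to within $\gamma/2$. If some estimate is at least $3\gamma/2$, add that $P$ to the new list, subtract $\gamma\bar\zeta e(-P)$ from $R$, and repeat.

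Each subtraction lowers $\norm{R}^2$ by at least $\gamma^2$. So there are at most $\gamma^{-2}$ subtractions, and $R$ stays bounded. At the end $|\E\, Re(P^*)|\le3\sqrt2\,\gamma\le5\gamma$, whereas $|\E\, fe(P^*)|\ge10\gamma$. Hence
\[ \gamma\sum_P\big|\E\, e(P^*-P)\big|\ge5\gamma, \]
where the sum is over the new list. Some term is at least $5\gamma^2$, as required.

Finally, repeat the whole construction for $O(\eta^{-1}\log(1/\delta_0))$ independent points $y$, and output the union of the lists.
\end{proof}

\subsection{Putting things together}

\begin{proof}[Proof of Theorem \ref{thm:opt}]
By adding unused variables we may assume that $m'\ge d$. We may also assume that $2p^{m'-n}\le\eps$, since otherwise exhaustive search takes constant time. Let $E=\cP(\F^{m'})$, and expand
\[ F(x,u)=\sum_{\xi\in E^*}f_\xi(x)e(\xi(u)),\qquad|f_\xi|\le1 . \]
For $P\in\cP(V)$, the function $P^\xi(x)=\xi(x^*P)$ is a polynomial of degree at most $d$ on $V^{m'}$, and $\val_F(P)=\sum_\xi\E\, f_\xi e(P^\xi)$.

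Let $P_0$ be optimal, put $\eta=\eps/|E|$, and let
\[ S=\{\xi\in E^*:\ |\E\, f_\xi e(P_0^\xi)|\ge\eta\}. \]
Apply Lemma \ref{lem:list} to each $f_\xi$, with $\delta_0=1/(10|E|)$. With probability at least $0.9$, for every $\xi\in S$ the corresponding list contains a polynomial $Q_\xi$ with $|\E\, e(P_0^\xi-Q_\xi)|\ge\eta^2/80$. The algorithm tries all of the boundedly many possibilities for $S$ and $(Q_\xi)_{\xi\in S}$. We analyse the correct one.

\emph{Averaging out the other frequencies.} For any space $V'$, define the linear map $\Phi_{V'}(P)=(P^\xi)_{\xi\in S}$ on $\cP(V')$, and let $\cK(V')$ be its kernel. These maps commute with pullbacks: $\Phi_{V'}(\alpha^*P)=\alpha^*\Phi_V(P)$ for every linear $\alpha:V'\to V$. Put $U=\cK(\F^{m'})$ and
\[ F'(x,u)=\E_{u'\in U}F(x,u+u'). \]
Evaluating at the identity map of $\F^{m'}$ shows that every $\xi\in S$ vanishes on $U$. So the passage from $F$ to $F'$ deletes only frequencies outside $S$, and
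\begin{equation}\label{eq:avg1}
\val_{F'}(P_0)\ge\val_F(P_0)-\eps .
\end{equation}
If $x:\F^{m'}\to V$ is injective, it has a left inverse, and so $x^*$ maps $\cK(V)$ onto $U$. A random $x$ is injective except with probability $p^{m'-n}$. Hence, for every $P$,
\begin{equation}\label{eq:avg2}
\E_{\kappa\in\cK(V)}\val_F(P+\kappa)\ge\val_{F'}(P)-\eps .
\end{equation}

\emph{The image of $\Phi$ is locally testable.} Let $G:V^{m'}\to\F^S$ have degree at most $d$, and suppose that $G\notin\im\Phi_V$. We claim that $x^*G\notin\im\Phi_{\F^{m'}}$ for at least a $p^{-d}$ fraction of all $x\in V^{m'}$.

Each monomial of $G$ involves at most $d$ of the $n$ coordinates of $V$. By inclusion--exclusion, $G$ is a linear combination of its pullbacks under the projections of $V$ onto sets of at most $d$ coordinates. Each such projection factors through $\F^{m'}$. If every $x^*G$ lay in $\im\Phi_{\F^{m'}}$, then all these pullbacks would lie in $\im\Phi_V$, and so would $G$.

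Thus there is a linear functional $\ell$ that vanishes on $\im\Phi_{\F^{m'}}$ and for which $x\mapsto\ell(x^*G)$ is not identically zero. This function is a polynomial of degree at most $d$, so it is nonzero on at least a $p^{-d}$ fraction of the points. The claim follows.

\emph{The search.} Define $F''(x,v)=F'(x,u)$ if $v=\Phi_{\F^{m'}}(u)$ for some $u\in E$, and $F''(x,v)=-3p^d$ otherwise. This is well defined because $F'(x,\cdot)$ is invariant under $U$. We have $\val_{F''}(\Phi_V(P))=\val_{F'}(P)\ge-1$ for every $P$. By the claim, $\val_{F''}(G)\le-2$ whenever $G\notin\im\Phi_V$.

Apply Lemma \ref{lem:near} to the rescaled objective $F''$ and the map $(Q_\xi)_{\xi\in S}$, with $\Phi_V(P_0)$ in the role of $P^*$. It returns $G$ with $\val_{F''}(G)\ge\val_{F'}(P_0)-\eps>-2$. Hence $G=\Phi_V(P)$ for some $P$. Gaussian elimination finds such a $P$ and a basis of $\cK(V)$.

By \eqref{eq:avg1} and \eqref{eq:avg2}, a random $\kappa\in\cK(V)$ gives $\E_\kappa\val_F(P+\kappa)\ge\val_F(P_0)-3\eps$. So $\val_F(P+\kappa)\ge\val_F(P_0)-4\eps$ with probability at least $\eps/3$. We sample $O(1/\eps)$ such maps for each possibility tried, estimate their values to within $\eps/2$, and output the best. Its value is at least $\val_F(P_0)-5\eps$ with constant probability. Amplifying and rescaling $\eps$ gives the theorem.

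The parameters $m$ and $m'$ of the calls in degree $d-1$ depend only on $d$, $m$ and $m'$. So the exponent $c$ is independent of $r$ and $\eps$.
\end{proof}

\section{Discussion}

The error in Theorem \ref{thm:csp} cannot be reduced to $N^{-\gamma}$ in polynomial time, for any $\gamma>0$, unless $\mathrm{NP}\subseteq\mathrm{BPP}$. To see this, place a Max-Cut instance on a quotient of $V$ of size about $N^{\gamma/3}$, and let $\pi_x$ reward a cut between $L_1x$ and $L_2x$ when their images are adjacent. The two points are independent, so an optimal assignment may be taken constant on the fibres, and the approximation determines the maximum cut.

For constant $\eps$ our dependence on $\eps$ is very poor. In the problems treated by \cite{BC,CBADG,ADGG}, those algorithms remain far more efficient. The only inexplicit constant in our proof comes from Theorem \ref{thm:inverse}, and quantitative for its conclusion are available in many cases \cite{GP,Mil}. A reasonable bound would also require a more economical form of Sections \ref{sec:find} and \ref{sec:opt}.

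The optimal value of a dense CSP can be estimated from a sample of constant size \cite{AFKK}. We do not know whether the optimal value of a $\Psi$-CSP can be estimated from its restriction to a random subspace of constant dimension. Our algorithm follows a solution that is known to exist globally, and it does not show that local solutions extend.

It is also natural to ask for the same theorem in $\Z/N\Z$. The sharpening step uses little beyond the pairwise independence of the forms. The flag of subspaces would have to be replaced by nested progressions, and the polynomials by nilsequences.

\end{document}
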